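\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\FF}{{\mathbf F}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\QQ}{{\mathbf Q}}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\ee}{{\mathbf e}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\LL}{{\mathscr L}}
\newcommand{\GG}{{\mathcal G}}
\begin{document}

\title[The McCullough--Wanderley conjectures]{The McCullough--Wanderley conjectures over all finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjectures of McCullough and Wanderley on Markoff triples and Nielsen classes of generating pairs of $\SL(2,\FF_q)$, for every prime power $q$. The main tool is a variation of McShane's identity in characteristic $p$, attached to an arbitrary finite invariant set of characters of the once punctured torus group.
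\end{abstract}

\maketitle

\section{{\bf Introduction}}\label{s:intro}

Let $\pi$ be the fundamental group of a once punctured torus, with free basis $\{a,b\}$. For a representation $\rho$ of $\pi$ into $\SL(2)$ over a field, the traces of $\rho(a),\rho(b),\rho(ab)$ give a point of the surface
\begin{equation}\label{eqn:markoff}
X_\mu:\quad x^2+y^2+z^2-xyz=\mu,
\end{equation}
where $\mu-2$ is the trace of the commutator. Changes of basis act on $X_\mu$ through the group $\Gamma$ generated by the permutations of the coordinates and the involution $z\mapsto xy-z$.

A triple over $\FF_q$ is {\it essential} if it comes from a surjection onto $\SL(2,\FF_q)$. Darryl McCullough and Marcus Wanderley conjectured in \cite{MW} that $\mu$ determines the $\Gamma$-orbit of an essential triple, and that the commutator determines the Nielsen class of a generating pair. They checked this by computer for $q\le101$, and proved it when $q-1$ is prime and $q+1$ is three times a prime.

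The case of a prime field $\FF_p$ has since received much attention. For $\mu=0$ it is Baragar's conjecture \cite{Bar}, proved for large $p$ by Bourgain--Gamburd--Sarnak \cite{BGS} together with Chen \cite{Chen1}. For general $\mu$ it was proved by Martin \cite{Mar2} when $24504480\nmid p^2-1$, and by Chen \cite{Chen2}, using work of Kingsbury-Neuschotz \cite{KN}, for all large $p$. Jiang \cite{Jiang} showed that $p>10^{320}$ suffices. These results do not treat proper extensions of $\FF_p$.

In a different direction, Bowditch \cite{Bow} proved McShane's identity by means of the edge value $z/xy$, which is a conserved flow on the tree of Markoff triples with $\mu=0$. H.~Hu, S.~P.~Tan and Y.~Zhang \cite{HTZ} found, by summing around the complementary regions of the tree, a rational correction which is conserved for every $\mu$. It gives an identity whose summand is
\begin{equation}\label{eqn:hmu}
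h_\mu(y)=\frac12\left(1-\frac{y^2-\frac23\mu}{y(y^2-\mu)}\sqrt{y^2-4}\right).
\end{equation}

The rational factor in (\ref{eqn:hmu}) is the average of $1/(y-x')$ over the finite invariant set of points $(x',y',z')\in X_\mu$ with two zero coordinates. The construction of \cite{HTZ} works for any finite invariant set. We apply it to orbits over a finite field, and the resulting identity is restrictive enough to classify them.

\begin{thm}\label{thm:main}
For every prime power $q$ and every $\mu\in\FF_q$, any two essential triples in $X_\mu(\FF_q)$ lie in the same $\Gamma$-orbit.
\end{thm}

Martin \cite[Theorem 1.5]{Mar2} showed that this statement implies the classification and $T$-classification conjectures of \cite{MW}. The former reads as follows.

\begin{thm}\label{thm:nielsen}
For every prime power $q$, two generating pairs of $\SL(2,\FF_q)$ are Nielsen equivalent if and only if the commutator of one is conjugate to the commutator of the other or to its inverse.
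\end{thm}

Let $k=\overline{\FF}_p$. For $\mu\ne4$, the points of $X_\mu(k)$ correspond to conjugacy classes of irreducible representations. Call a point {\it exceptional} if two of its coordinates vanish, or if the image in $\mathrm{PSL}(2,k)$ is $A_4$, $S_4$ or $A_5$. For $q>13$, Theorem \ref{thm:main} is part of the next theorem, which also covers the triples coming from $\mathrm{PGL}(2,\FF_q)$.

\begin{thm}\label{thm:orbits}
Let $q>13$ be a power of $p$ and let $\mu\in\FF_q\setminus\{4\}$. Let $\mathcal E$ be the set of non-exceptional points of $X_\mu(k)$ with $\FF_p(\mu,x^2,y^2,z^2)=\FF_q$. Then $\mathcal E_1=\mathcal E\cap X_\mu(\FF_q)$ is one $\Gamma$-orbit. Its complement $\mathcal E_2$ in $\mathcal E$ is one $\Gamma$-orbit if $p$ is odd, and is empty if $p=2$.
\end{thm}

\noindent{\bf Remark.}
Several other ideas are borrowed. Summing edge values over an orbit modulo $p$, and bounding the number of orbits by linear relations among orbit sums, are due to Martin \cite{Mar1,Mar2}. Conics on which a Dehn twist is transitive are the starting point of \cite{BGS}. Chen \cite{Chen2} degenerates the torus to a three-punctured sphere and varies the place above $p$. We do the same, using Jacobi sums where he uses stable reduction. The role of Galois conjugates in isolating the polyhedral orbits goes back to Dubrovin--Mazzocco \cite{DM}.

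\medskip

Section \ref{s:prelim} fixes the notation and states three propositions and a linear version of the main theorem. All of these are proved in \S\ref{s:proofs}. The elementary lemmas on digit sequences needed there are collected in \S\ref{s:appendix}.

\section{Preliminary setting and formulations}\label{s:prelim}

Fix $\mu\in k$ with $\delta:=\mu-4\ne0$. Write $\mu=2+\kappa+\kappa^{-1}$ and let $m\ge2$ be the order of $\kappa$. The letter $q$ denotes a power of $p$, and $\Fr_q$ raises the coordinates to the $q$-th power. Thus $\mu\in\FF_q$ if and only if $q\equiv\pm1\pmod m$. The values $m=2,3,4,6$ correspond to $\mu=0,1,2,3$.

\vskip5pt

\textbf{Measures and conics.}
A {\it sign change} negates an even number of coordinates. A {\it measure} is a finitely supported function $\nu:X_\mu(k)\to k$ invariant under $\Gamma$ and the sign changes.

For $x=\lambda+\lambda^{-1}$ with $\lambda\ne\pm1$, the conic of points with first coordinate $x$ is given by
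\[
y=A+B,\qquad z=\lambda A+\lambda^{-1}B,\qquad AB=D:=\frac{x^2-\mu}{x^2-4}=1+\frac{\delta}{4-x^2}.
\]
The {\it twist} $(x,y,z)\mapsto(x,z,xz-y)$ multiplies $A$ by $\lambda$, and $z\mapsto xy-z$ exchanges $A$ and $B$. For $r\ge1$ put
\[
\nu_r(\lambda)=\sum\nu(P)A^r=\sum\nu(P)B^r,
\]
where $P$ runs over the conic. This vanishes unless $\lambda^r=1$.

\vskip5pt

\textbf{The series of a measure.}
Write $y=\eta+\eta^{-1}$ with $\eta^{-1}\in\ZZ[[y^{-1}]]$, and $\sqrt{y^2-4}=\eta-\eta^{-1}$. Define
\begin{equation}\label{eqn:hnu}
h_\nu(y)=\sum_{P'}\nu(P')\left(1-\frac{\sqrt{y^2-4}}{y-x'}\right)=-\sum_{r\ge1}M_r\eta^{-r},
\end{equation}
where $P'$ has first coordinate $x'=\lambda'+\lambda'^{-1}$ and $M_r=\sum\nu(P')(\lambda'^r+\lambda'^{-r})$.

\vskip5pt

\textbf{The sum around a region.}
Now regard $\lambda$ and $A$ as variables. Consider the Markoff map with value $x$ at the slope $1/0$ and value $y_d=\lambda^dA+\lambda^{-d}DA^{-1}$ at the slope $d\in\ZZ$. Its other values follow from the edge relation $z+w=xy$. At the slope $d/c$ we get a Laurent polynomial $y_{d/c}$ in $A$, with coefficients in $\ZZ[\lambda^{\pm1},D]$ and leading term $\lambda^dA^c$. For example,
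\[
y_{1/2}=\lambda A^2+E+\lambda^{-1}D^2A^{-2},\qquad E:=x(D-1).
\]
For $h\in y^{-1}k[[y^{-1}]]$ let
\[
K_r(h)=[A^{-r}]\sum_{0\le d/c<1}h(y_{d/c}),
\]
where $[A^{-r}]$ extracts a coefficient. This is a rational function of $\lambda$ without poles on $k\setminus\{0,\pm1\}$. Call $h$ {\it regular} if, for all $r\ge1$, the function $K_r(h)/(\lambda^r-1)$ has at most simple poles there.

\begin{prop}\label{prop:identity}
For every measure $\nu$ the series $h_\nu$ is regular, and $K_r(h_\nu)=-r\nu_r(\lambda)$ whenever $\lambda^r=1$ and $\lambda\ne\pm1$. The same holds over $\CC$.
\end{prop}

\textbf{Derivatives.}
For $U=\sum_{s\ge1}u_sy^{-s-1}$ put
\[
J_r(U)=[A^{-r}]\sum_{0\le d/c<1}U(y_{d/c})\,A\frac{\partial y_{d/c}}{\partial A},
\]
so that $J_r(-h')=rK_r(h)$. By the binomial theorem, the slope $0$ contributes
\begin{equation}\label{eqn:H}
H_r=\sum_{0\le i<r/2}(-1)^i\frac{r}{r-i}\binom{r-i}{i}u_{r-2i}D^i.
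\end{equation}
The {\it index} of $U\ne0$ is the least $n$ with $u_n\ne0$. The slope $d/c$ contributes only when $r\ge cn$. Hence, if $n\ge3$ and $u_{n+1}=0$,
\begin{equation}\label{eqn:J}
\begin{gathered}
J_r=H_r\quad(r<2n),\qquad J_{2n}=H_{2n}+2u_n\lambda^{-n},\\
J_{2n+2}=H_{2n+2}-(2n+2)u_nE\lambda^{-n-1}.
\end{gathered}
\end{equation}
If moreover $U=-h'$, then, with a dot for $d/d\lambda$,
\begin{equation}\label{eqn:Kdot}
\dot K_r=-\dot D\,[A^{1-r}]U(y_0)-
\begin{cases}
0& \text{if } r<2n,\\
u_n\lambda^{-n-1}\dot E& \text{if } r=2n+2,\ p\mid n+1.
\end{cases}
\end{equation}

\begin{prop}\label{prop:trivial}
Consider the elements
\[
U_1=\frac1{(y^2-\mu)\sqrt{y^2-4}}=y^{-3}+\cdots,\qquad
U_2=\frac{\sqrt{y^2-4}}{y^2(y^2-\mu)^2}=y^{-5}+\cdots
\]
of $\ZZ[\mu][[y^{-1}]]$. Both $J_r(U_1)$ and $J_r(U_2)$ are divisible by $(\lambda^r-1)/\gcd(\lambda^r-1,\lambda^4-1)$ in $\ZZ[\mu,\lambda^{\pm1},(\lambda^2-1)^{-1}]$.
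\end{prop}

These two series come from the McShane--Mirzakhani identity (see \cite{TWZ}) and the identity of \cite{HTZ}.

\vskip5pt

\textbf{Digits and admissibility.}
Fix a prime $\mathfrak p$ of $\overline\QQ$ with residue field $k$. Reducing $\exp(2\pi i\alpha)$ modulo $\mathfrak p$ gives an isomorphism $\ee:\ZZ_{(p)}/\ZZ\to k^*$. Write $\kappa=\ee(\gamma)$ and $\lambda^2=\ee(\beta)$. Let $\{\cdot\}$ be the fractional part and $\|\cdot\|$ the distance to $\ZZ$, and put
\[
\epsilon(\beta,\gamma)=\{\beta+\gamma\}+\{\beta-\gamma\}-2\{\beta\},\qquad
F(\beta,\gamma)=\sum_{i\ge0}\frac{\epsilon(p^i\beta,p^i\gamma)}{p^{i+1}}.
\]
The {\it digit} $\epsilon$ is $1$ if $\{\beta\}<\|\gamma\|$, is $-1$ if $\{\beta\}\ge1-\|\gamma\|$, and is $0$ otherwise. The {\it conjugates} of $(\beta,\gamma)$ are the pairs $(t\beta,t\gamma)$ with $t$ prime to both orders.

A {\it level} is a positive integer $R$ prime to $p$. With it we associate $r=2R$ if $p$ is odd, and $r=R$ if $p=2$. A {\it class} of level $R$ is a pair $\pm\beta\in\frac1R\ZZ/\ZZ$ with $2\beta\ne0$. It is {\it primitive} if $\beta$ has order $R$. Different classes give different values of $D$.

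A class of level $R$ is {\it admissible} if $rF\in\ZZ$ at all conjugates of $(\beta,\gamma)$. A measure is {\it admissible} if $\nu_r(\lambda)=0$ at every inadmissible class of every level.

\begin{prop}\label{prop:galois}
Let $Q$ be a power of $p$ with $\mu\in\FF_Q$, let $L=Q^2-1$, and let $\GG=\mathrm{Gal}(\overline\QQ/\QQ(\zeta_L))$. There is an action of $\GG$ on $X_\mu(\FF_Q)$ with the following properties.

{\rm(a)} It preserves the first coordinate, commutes with $\Fr_q$ whenever $\mu\in\FF_q$, and normalizes both the group of sign changes and the image of $\SL(2,\ZZ)=\mathrm{Out}^+(\pi)$.

{\rm(b)} Every $\GG$-invariant measure supported on $X_\mu(\FF_Q)$ is admissible.
\end{prop}

\textbf{Standard measures.}
We call the following measures {\it standard}. In (ii) and (iii) the listed triples are taken with all their permutations and sign changes.

(i) The {\it dihedral} measure, the indicator of the points with at least two zero coordinates.

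(ii) For $m=4,6,10$, the indicator of the orbit formed by $(1,0,w)$, $(1,w,w)$ and, if $m=10$, $(w,w,w)$. Here $w=1,\sqrt2,\mu-2$ respectively.

(iii) For $m=6$ and $p\ge7$, the indicator of the orbit formed by $(1,1,\varphi)$, $(1,1,\bar\varphi)$, $(-1,\varphi,\bar\varphi)$, $(0,\varphi,\bar\varphi)$, where $\varphi,\bar\varphi$ are the roots of $t^2=t+1$.

(iv) For $\mu\in\FF_q$, the indicator $\omega_q$ of $X_\mu(\FF_q)$ and, if $p$ is odd, the function $\omega_q'$ which counts the sign changes $\varepsilon$ with $\Fr_qP=\varepsilon P$.

The first three are supported on exceptional points \cite[\S11]{MW}. All are admissible. In (i), $A=0$ when $x\ne0,\pm2$. In (ii) and (iii), all digits of the classes that occur vanish, by Lemma \ref{lem:small}(a). For (iv), use Proposition \ref{prop:galois}.

Modulo $p$, an affine conic with $x\ne\pm2$ has $-1$ or $1$ points over $\FF_q$, according as its points at infinity are rational or not. For $x=\pm2$ it has $0$ points modulo $p$. Applying this also to the twisted forms $\Fr_qP=\varepsilon P$, and writing $[\,\cdot\,]$ for a truth value, we get
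\begin{equation}\label{eqn:moments}
\begin{aligned}
M_r(\omega_q)&=\sum_{\lambda^{q+1}=1}\lambda^r-\sum_{\lambda^{q-1}=1}\lambda^r=[\,q+1\mid r\,]+[\,q-1\mid r\,],\\
M_r(\omega_q')&=2\!\!\sum_{\lambda^{q+1}=\pm1}\!\!\lambda^r-2\!\!\sum_{\lambda^{q-1}=\pm1}\!\!\lambda^r=4[\,2q+2\mid r\,]+4[\,2q-2\mid r\,].
\end{aligned}
\end{equation}

The linear version of the main theorem is the following.

\begin{thm}\label{thm:linear}
Every admissible measure is a linear combination of standard measures.
\end{thm}

\section{{\bf Proofs of the theorems}}\label{s:proofs}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:nielsen}]
For $q\le13$ both theorems were verified in \cite{MW}. For $q>13$ an essential triple has $\mu\ne4$ and is not exceptional. It lies in $\mathcal E_1$, because $\FF_p(\mu,x^2,y^2,z^2)$ contains the square of every trace of $\rho$. So Theorem \ref{thm:orbits} gives Theorem \ref{thm:main}, and \cite[Theorem 1.5]{Mar2} then gives Theorem \ref{thm:nielsen}.
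\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbits}]
For $P\in\mathcal E$ there is a unique sign change $\varepsilon$ with $\Fr_qP=\varepsilon P$, and $\mathcal E_1$ is the set where $\varepsilon=1$. It follows that $\mathcal E_2$ is empty for $p=2$, and that every standard measure is constant on each of the invariant sets $\mathcal E_i$.

For $i=1$ let $d=q\pm1$, with $4\mid d$ if $q$ is odd. For $i=2$ let $d=2q+2$. Choose $\lambda$ of order $d$ with $x^2\ne\mu$. This is possible because $\lambda^2$ has order at least $8$. That order also exceeds $\sqrt q+1$, so $x^2$ generates $\FF_q$. No point with first coordinate $x$ is exceptional.

Let $C$ be the set of points of $\mathcal E_i$ with first coordinate $x$. It consists of the rational points of one smooth conic if $i=1$, and of two twisted conics with $q+1$ points each if $i=2$. Thus $C$ has $d$ points and is a single orbit of the twist.

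Take $Q=q^2$, and let $O$ be the orbit of $C$ under the group generated by $\SL(2,\ZZ)$ and the sign changes. Both $\GG$ and $z\mapsto xy-z$ normalize this group and preserve $C$. Hence the indicator of $O$ is a $\GG$-invariant measure. By Proposition \ref{prop:galois} and Theorem \ref{thm:linear} it is constant on $\mathcal E_i$, so $O=\mathcal E_i$.

It remains to dispense with the sign changes when $p$ is odd. Take $(x,y,z)\in C$ with $y\ne\pm2$. Both $\lambda$ and $-\lambda$ have even order, so twists join $(x,y,z)$ to $(x,-y,-z)$, and $(-x,y,-z)$ to $(-x,-y,z)$. One of the traces $\pm y$ has eigenvalues of even order, so a twist fixing the second coordinate joins the two pairs. Hence all four points lie in one $\Gamma$-orbit, and this orbit is $O$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:identity}]
For points $P=(x,y,z)$ and $P'=(x',y',z')$ of $X_\mu$ put
\[
\phi(P,P')=\frac{z+z'-xy'}{(x-x')(y-y')},\qquad \Phi(P)=\sum_{P'}\nu(P')\phi(P,P').
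\]
For the dihedral measure over $\CC$ with $\mu\ne0$, the function $\frac1{12}(\Phi(x,y,z)+\Phi(y,x,z))$ is the edge value of \cite{HTZ}, and $h_\nu=12h_\mu$.

Applying $(x,y,z)\mapsto(y,x,xy-z)$ to both points turns $\phi$ into $1-\phi$. Subtracting the equations (\ref{eqn:markoff}) for $P$ and $P'$ shows that the three simultaneous cyclic permutations of $\phi$ have sum $1$. These are Bowditch's edge and vertex relations. As $\nu$ is invariant, they give
\begin{equation}\label{eqn:flow}
\Phi(u,v,z)=\Phi(u,w,v)+\Phi(w,v,u),\qquad w=uv-z.
\end{equation}

Split $h_\nu=h^++h^-$, where
\[
h^+(y)=\sum\nu(P')\frac{\eta^{-1}}{y-x'},\qquad h^-(y)=\sum\nu(P')\frac{\eta^{-1}-x'}{y-x'}.
\]
Let $u,v$ be the values of our Markoff map at Farey neighbors in $[0,1]$ with denominators $c,c'$. Let $z$ be the value at their common neighbor with denominator $|c-c'|$. We claim that, as Laurent series in $A^{-1}$,
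\begin{equation}\label{eqn:estimate}
\Phi(u,v,z)=h^+(u)+h^-(v)+O(A^{-\max(c,c')}).
\end{equation}
Suppose $c\le c'$ and write $u=\eta+\eta^{-1}$. From $(z-\eta^{-1}v)(z-\eta v)=\mu-u^2$ we get $z=\eta^{-1}v+O(1)$. Hence $\phi=\eta^{-1}/(u-x')+O(A^{-c'})$, while $h^-(v)=O(A^{-c'})$. If $c\ge c'$ and $v=\eta+\eta^{-1}$, the same argument gives $\phi=(\eta^{-1}-y')/(v-y')+O(A^{-c})$. This proves (\ref{eqn:estimate}).

Subdividing $[0,1]$ repeatedly by (\ref{eqn:flow}), we obtain the branch identity
\begin{equation}\label{eqn:branch}
\Phi(y_0,y_1,x)=h^+(y_0)+h^-(y_1)+\sum_{0<d/c<1}h_\nu(y_{d/c}).
\end{equation}
Let $g(A)=\Phi(x,y_0,y_1)$. By (\ref{eqn:flow}) applied to $(x,y_1,y_2)$, the left side of (\ref{eqn:branch}) equals $g(\lambda A)-g(A)$. Comparing coefficients gives
\begin{equation}\label{eqn:telescope}
K_r(h_\nu)=(\lambda^{-r}-1)\,[A^{-r}]\big(g(A)-h^-(y_0)\big).
\end{equation}
The coefficients of $h^-(y_0)$ are polynomials in $D$. Also
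\[
[A^{-r}]g=\sum\nu(P')\frac{b_r(\lambda,P')}{x-x'},\qquad b_r=[A^{-r}]\frac{y_1+z'-xy'}{y_0-y'},
\]
and $b_r$ is a polynomial in $\lambda^{\pm1},D,y',z'$. So $h_\nu$ is regular.

Finally, suppose $x'=x$ and $P'$ has coordinates $A',B'$ on the conic. Then
\begin{equation}\label{eqn:residue}
\frac{y_1+z'-xy'}{y_0-y'}=\frac{(\lambda A-\lambda^{-1}A')(A-B')}{(A-A')(A-B')},
\quad\text{so}\quad b_r=(\lambda-\lambda^{-1})A'^r.
\end{equation}
At a common zero, $(\lambda^{-r}-1)/(x-x')$ takes the value $-r/(\lambda-\lambda^{-1})$. Substituting in (\ref{eqn:telescope}) completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trivial}]
The divisor is monic, so it suffices to show that $J_r(U_i)=0$ for $0<\mu<4$ and complex $\lambda$ with $\lambda^r=1\ne\lambda^4$.

Write $\sqrt\mu=2\cos\theta_0$. The compact component of the real locus is swept out by the ellipses $x'=2\cos\theta$, with $\theta_0\le\theta\le\pi-\theta_0$. The invariant area $dx'dy'/|2z'-x'y'|$ equals $d\theta\,d\psi$, where $\psi=\arg A'$. For $|\lambda|\ne1$, the proof of (\ref{eqn:telescope}) applies with sums replaced by integrals against this area.

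By (\ref{eqn:residue}), $\int b_r\,d\psi$ vanishes at $\lambda=e^{\pm i\theta}$. Hence $[A^{-r}]g$ extends holomorphically to $\CC\setminus\{0,\pm1\}$, and $K_r$ vanishes at the $r$-th roots of unity other than $\pm1$. Here $M_r=0$ for odd $r$, and $rM_r=-4\sin r\theta_0$ for even $r$. Since
\[
\sum_{j\ge1}\sin(2j\theta_0)\,\eta^{-2j}=\frac{\sin2\theta_0}{y^2-\mu},
\]
the derivative of (\ref{eqn:hnu}) is a nonzero multiple of $U_1$. This proves the assertion for $U_1$.

The assertion for $U_2$ follows from Proposition \ref{prop:identity} for the dihedral measure, because differentiating (\ref{eqn:hmu}) gives
\begin{equation}\label{eqn:dihedral}
3h_\mu'=(\mu-6)U_1+\mu^2U_2.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:galois}]
The Tate curve defines an outer Galois action on the profinite completion $\hat\pi$. We use its description by Ihara and Nakamura \cite{IN,Nak}. Let $Y=\mathbf P^1\setminus\{0,1,\infty\}$, and let $\Pi$ be its geometric fundamental group, based at a rational tangent vector at $0$. There are a basis $\{a,b\}$ and a path $\ell$ to a rational tangent vector at $\infty$ with these properties. The group $\Pi$ is the closed subgroup of $\hat\pi$ generated by the loops $a$ about $0$ and $b^{-1}a^{-1}b$ about $\infty$. The Galois action is the natural one on $\Pi$, and
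\[
\sigma(b)=b\,\ell^{-1}\sigma(\ell).
\]

The cyclotomic character is $1$ modulo $L$ on $\GG$. So precomposition with $\sigma\in\GG$ preserves the traces of $a$ and of the commutator, and acts on $X_\mu(\FF_Q)$. Like every automorphism of $\hat\pi$, it commutes with Frobenius and normalizes the sign changes. This action and that of $\SL(2,\ZZ)$ both come from the fundamental group of $\mathcal M_{1,1}$ over $\QQ$, in which the closure of $\SL(2,\ZZ)$ is normal. This proves (a).

For (b), suppose $\nu_r(\lambda)\ne0$ at a class $\pm\beta$ of level $R$. Write $\lambda=\ee(\alpha)$, and choose the sign of $\gamma$ so that $\beta+\gamma\ne0$. Let $\LL_\theta$ be the Kummer sheaf over $\QQ(\zeta_L)$ with coefficients in $\FF_{Q^2}$ and monodromy $\ee(\theta)$. Let $\mathscr H$ be the sheaf on the $s$-line given by Euler's integral,
\[
\mathscr H_s=H^1_c\big(\mathbf A^1\setminus\{0,1,s\},\ \LL_{\beta-\gamma}(u)\otimes\LL_\gamma(1-u)\otimes\LL_\gamma(s-u)\big).
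\]
On $Y$ this is the hypergeometric local system of rank two. Up to transposition, its monodromies at $0$ and $1$ are the classical matrices
\[
\begin{pmatrix}\lambda^2&\kappa-\lambda^2\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\1-\kappa&\kappa^2\end{pmatrix}.
\]
So $\mathscr V=\mathscr H\otimes\LL_{-\alpha}(s)\otimes\LL_{-\gamma}(s-1)$ is geometrically indecomposable, with traces $x,\mu-2,x$ at $0,1,\infty$.

A point of the conic is a representation in which $\rho(a)=\mathrm{diag}(\lambda,\lambda^{-1})$ and $\rho(b)$ has diagonal entries $A,B$. If $D\ne0$, then $\rho|_\Pi$ is irreducible, hence isomorphic to $\mathscr V$. If $D=0$, there are two indecomposable representations with these traces. They occur on the two lines $A\ne0=B$ and $A=0\ne B$, so $\rho|_\Pi\cong\mathscr V$ on one of the lines.

Suppose $\rho|_\Pi=\mathscr V$, and let $\sigma$ act on the fibers at the two tangent vectors by $\sigma_0$ and $\sigma_\infty$. Put $f=\rho(b)\ell^{-1}$. Then $\rho\circ\sigma$ is conjugate, by $\sigma_0$, to the representation
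\[
a\mapsto\rho(a),\qquad b\mapsto\sigma_0^{-1}f\sigma_\infty f^{-1}\rho(b).
\]
Both $\sigma_0$ and $f\sigma_\infty f^{-1}$ commute with $\rho(a)$, and their quotient has determinant one. Hence $(A,B)$ becomes $(\chi^{-1}A,\chi B)$. Here $\chi=\chi_\infty/\chi_0$, where $\chi_0$ is the character of $\GG$ on the $\lambda^{-1}$-eigenline at $0$, and $\chi_\infty$ is that on the $\lambda$-eigenline at $\infty$. As $\nu$ is invariant and $\sum\nu A^r=\sum\nu B^r\ne0$, we conclude that $\chi^r=1$.

We now compute $\chi$ up to characters with values in $\pm\langle\lambda\rangle$, which do not affect $\chi^r$. Consider the line
\[
W(\theta)=H^1_c\big(Y,\LL_\theta(u)\otimes\LL_\gamma(1-u)\big).
\]
The stalk of $\mathscr H$ at $s=0$ is $W(\beta)$. It injects into the nearby fiber, since the kernel is a quotient of $H^0_c$ of a punctured closed disc. So $\GG$ acts on $W(\beta)$ by $\chi_0$. Writing $s-u=s(1-u/s)$, we see in the same way that it acts on $W(\beta-\gamma)$ by $\chi_\infty$.

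By the trace formula, geometric Frobenius at a prime not dividing $pL$ acts on $W(\theta)$ by a Jacobi sum, reduced modulo $\mathfrak p$. Extend this sum multiplicatively to ideals. Weil's theorem \cite{Weil} says that on a principal ideal $(\xi)$, with $\xi\equiv1\pmod{L^2}$, its value is
\[
\prod_{t\in(\ZZ/L)^*}\tau_t^{-1}(\xi)^{\{t\theta\}+\{t\gamma\}-\{t\theta+t\gamma\}},
\]
where $\tau_t(\zeta_L)=\zeta_L^{\pm t}$, with a fixed sign depending on conventions. This also holds for $\theta=0$, when the sum is $1$. Dividing the formulas for $\theta=\beta-\gamma$ and $\theta=\beta$, we get
\[
\prod_t\tau_t^{-1}(\xi)^{r\epsilon(t\beta,t\gamma)}\equiv1\pmod{\mathfrak p}
\]
for all such $\xi$ prime to $p$.

Fix $t$ and a generator $g$ of $\FF_{Q^2}^*$. By the Chinese remainder theorem we may choose $\xi$ with $\tau_t^{-1}(\xi)^p\equiv g$, and $\tau_{t'}^{-1}(\xi)\equiv1$ for $t'\notin t\langle p\rangle$. Then $\tau_{tp^i}^{-1}(\xi)\equiv g^{p^{-i-1}}$, and the product is $g^{rLF(t\beta,t\gamma)}$. Hence $rF(t\beta,t\gamma)\in\ZZ$, and the class is admissible.
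\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Let $\nu$ be an admissible measure.

\smallskip
{\it Step 1: the index of a measure.}
If $p$ is odd, the series $-h_\nu'=\sum u_sy^{-s-1}$ involves only even $s$. Subtract the combination of $U_1$ and $U_2$ that makes $u_2=u_4=0$. If $p=2$, only odd $s$ occur. Subtract a multiple of the series of the dihedral measure, which has $M_1=\sqrt\mu\ne0$, to make $u_1=0$. Call the result $U$. By Propositions \ref{prop:identity} and \ref{prop:trivial},
\begin{equation}\label{eqn:vanish}
J_r(U)=-r^2\nu_r(\lambda)\quad\text{at every class of level }R.
\end{equation}
In particular $J_r(U)$ vanishes at the inadmissible classes.

Suppose $U=0$. On a conic with $x\ne0,\pm2$ we then have $\nu_r(\lambda)=0$ for all $r$ prime to $p$. (For odd $p$ and odd $r$, use a sign change.) As $\nu_r$ has period prime to $p$, this holds for all $r$. By Vandermonde's determinant, $\nu$ vanishes on the conic except at $A=B=0$.

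So any non-dihedral orbit in the support lies in $\{0,\pm2\}^3$. For $p=2$ there is no such point. On the conic $x=2$ we have $(y-z)^2=\delta$, so the twist produces $p$ values of $y$. This leaves only $p=3$ and the orbit of $(1,0,1)$, which is standard. Thus the theorem holds when $U=0$.

Otherwise we call the index $n$ of $U$ the {\it index of $\nu$}. Put $N=n/2$ if $p$ is odd, and $N=n$ if $p=2$. Then $N\ge3$ and $J_n=u_n$. So if $p\nmid N$, then $\nu_n(\lambda)\ne0$ at every class of level $N$, and all these classes are admissible.

It suffices to find a combination of standard measures with index $n$, since subtracting a multiple of it raises the index. To see that this process stops, let $Q$ be an even power of $p$ such that $\FF_Q$ contains $\sqrt\mu$ and the coordinates of the support. Each measure used below either is supported over $\FF_{p^2}$, or is $\omega_q$ with $n=q-1$, or is $\omega_q'$ with $n=2q-2$; see (\ref{eqn:moments}). In the last two cases $\nu_n(\lambda)\ne0$ for some $\lambda$ of order $n$, so $n\mid Q\pm1$. This forces $\FF_q\subset\FF_Q$ or $\FF_{q^2}\subset\FF_Q$ respectively. We therefore stay in the finite-dimensional space of functions on $X_\mu(\FF_Q)$.

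We shall use one consequence of regularity: if $h$ is regular and $p^a\mid r$, then $\dot K_r(h)$ vanishes to order at least $p^a-2$ at every $r$-th root of unity other than $\pm1$.

\smallskip
{\it Step 2: $p=2$.}
Here $U=-h'$ with $h$ regular, $\dot D=0$ and $E=\mu/x$. By (\ref{eqn:Kdot}), $\dot K_{2n+2}$ has no zero on $k\setminus\{0,1\}$. Since $4\mid2n+2$, it follows that $n+1$ is a power $q\ge4$ of $2$. Lemma \ref{lem:field}(b) gives $\mu\in\FF_q$, and we take $\omega_q$.

\smallskip
{\it Step 3: $p$ odd and $N>p$.}
We first show that $U=-h'$ with $h$ regular. The coefficient of $\eta^{-2p}$ vanishes in both $\sqrt{y^2-4}\,U$ and $\sqrt{y^2-4}\,h_\nu'$.

If $\mu\ne0$, then by (\ref{eqn:dihedral}) we may change $\nu$ by a multiple of the dihedral measure so that $U=-h_\nu'+cU_1$. The coefficient of $\eta^{-2p}$ in $1/(y^2-\mu)$ is $(\kappa-\kappa^{-1})^{p-1}\ne0$. Hence $c=0$.

If $\mu=0$, we may similarly arrange that $U=-h_\nu'+cU_2$, and now
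\[
\sqrt{y^2-4}\,U_2=\sum_{j\ge1}(-1)^j\,\frac{j^5-j}{30}\,\eta^{-2j}.
\]
For $p=3,5$ this gives $c=0$. For $p\ge7$ it shows that $U_2$ has a $p$-integral primitive, whose reduction is regular by Proposition \ref{prop:trivial}.

So $h$ exists, and in particular $p\nmid N$. Since $\dot D=2\delta\lambda(\lambda^2+1)/(\lambda^2-1)^3$, regularity also gives:
\begin{equation}\label{eqn:Ddot}
\text{if $2p\mid r$ and $\dot K_r\in k^*\dot D$, then $r=2p^a$ or $(p,r)=(3,12)$.}
\end{equation}

Suppose $p\mid N+1$. Then $\dot K_{n+2}=-u_n\dot D$, so either $N=q-1$ or $(p,N)=(3,5)$. In the first case Lemma \ref{lem:field}(b) gives $\mu\in\FF_q$, and we take $\omega_q'$. In the second, $H_{14}$ has degree two in $D$, so one of the three classes of level $7$ is admissible. This contradicts Lemma \ref{lem:three}.

Suppose $p\nmid N+1$. We claim that $n+1$ is a power $q$ of $p$. Given this, Lemma \ref{lem:field}(b) gives $\mu\in\FF_q$, and we take $\omega_q$. As $H_{n+2}$ has degree one, at most one class of level $N+1$ is inadmissible. So for $p\ge5$ the claim is Lemma \ref{lem:pair}.

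Let $p=3$ and suppose the claim fails. Then $n\equiv2\pmod6$ and $n\ge14$. We show by induction on the multiples $r$ of $6$ with $n<r\le2n+2$ that
\begin{equation}\label{eqn:induction}
[A^{1-r}]U(y_0)=u_{r-2}.
\end{equation}
Terms with $3\mid s$ are absent. Terms with $s\equiv2\pmod3$ do not contribute, because $y_0^{-s-1}$ is a cube. If $s\equiv1\pmod3$ and $s\le r-8$, then by induction and (\ref{eqn:Ddot}) we have $u_s=0$ unless $s=2q-2$ for some $q$. In that case $y_0^{-s-1}=y_0(y_0^{-2})^q$ has no term $A^{-i}$ with $2q+1<i<4q-1$, whereas $2q+6\le r\le4q-2$. This proves (\ref{eqn:induction}).

Write $n+1=3^an'$ with $3\nmid n'$, so $n'\ge5$. By (\ref{eqn:Kdot}) and (\ref{eqn:induction}), modulo $\lambda^{n+1}-1$,
\[
\dot K_{2n+2}\equiv-u_{2n}\dot D-u_n\dot E=-\frac{\delta\dot x}{(4-x^2)^2}\big(u_n(x^2+4)+2u_{2n}x\big).
\]
The quadratic factor must vanish at the $(n'-1)/2$ values of $x$ with $\lambda^{n'}=1\ne\lambda$. So $n'=5$, and the factor is proportional to $x^2+x-1$. This is impossible, as $4\ne-1$ in $k$.

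\smallskip
{\it Step 4: $p=N=3$.}
The pairs $(u_6,u_{12})$ of $-h_\nu'$, $U_1$ and $U_2$ are $(0,0)$, $(\mu\delta,\mu\delta^4)$ and $(2\delta,2\delta^4)$. So we may normalize $U$ by $u_6=1$ and $u_{12}=\delta^3$.

If a class of level $7$ is admissible, then no class of level $4$ or $5$ is, by Lemma \ref{lem:three}. Hence $H_8=u_8-8D$ vanishes at $D=1+\delta/2$, and $H_{10}=u_{10}-10u_8D+35D^2$ has two roots with sum $2+\delta$. This gives $\delta=1$.

Otherwise $J_{14}$ vanishes when $\lambda^7=1\ne\lambda$, that is, when $x^3+x^2+x-1=0$. Put $v=1/(4-x^2)$. At these points $D=1+\delta v$ and $E=\delta(1+2v^2)$, and (\ref{eqn:J}) gives
\[
J_{14}=u_{14}+\delta^3D+2u_{10}D^2+E=\text{constant}+(\delta^4+u_{10}\delta)v+2\delta(u_{10}\delta+1)v^2.
\]
There are three values of $v$, so $\delta^4=1$.

In both cases $m\in\{2,4,10\}$. The coefficient $u_6$ of $U$ is a nonzero linear form in $(M_2,M_4)$. It vanishes on the dihedral measure, for which $(M_2:M_4)=(1:\mu-1)$. For $m=2,4$ we take $\omega_3'$, which has $(M_2,M_4)=(0,1)$. For $m=10$ we take the measure (ii). Its first coordinate is $\pm w$, $\pm1$, $0$ at $20$, $12$, $8$ points respectively. So it has $(M_2,M_4)=(-w,w+1)$, which is not proportional to $(1,w+1)$.

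\smallskip
{\it Step 5: $p\ge5$ and $N\le p$.}
Here we use Lemma \ref{lem:small} to recognize inadmissible classes.

Suppose $N\ge p-1$. The primitive classes of level $p+2$ are inadmissible, and there are at least three of them. Since
\[
H_{2p+4}=u_{2p+4}-4u_{2p+2}D+2u_{2p}D^2,
\]
we get $u_{2p}=u_{2p+2}=0$. So $N=p-1$ and $H_{2p+2}=-u_nD^2$. If $\mu\notin\FF_p$, then $D\ne0$ at level $p+1$. All classes of that level are then admissible, contrary to Lemma \ref{lem:field}(b). Hence $\mu\in\FF_p$, and we take $\omega_p'$.

Suppose $N<p-1$. Then either $N=(p\pm1)/2$, or
\begin{equation}\label{eqn:list}
(N,m)\in\{(3,4),(3,6),(3,10),(4,6),(5,6)\}.
\end{equation}

Assume first that (\ref{eqn:list}) fails and $p=5$. Then $N=3$, and Lemma \ref{lem:field}(d) with (\ref{eqn:gammastar}) leaves $m=2,3$. The value $F(\frac13,\frac13)=-\frac1{24}$ excludes $m=3$. For $m=2$ we take $\omega_5$. Its support meets the conic $x=1$ in one twist orbit with $A\ne0$, so it has index $6$ by (\ref{eqn:vanish}).

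Assume next that (\ref{eqn:list}) fails and $p\ge7$. The case $(p,N,m)=(7,4,10)$ is excluded by Lemma \ref{lem:field}(a), as $\frac1{10}<\frac14<\frac3{10}$. In all other cases, at least two classes of level $(p+3)/2$ are inadmissible. Since $H_{p+3}=u_{p+3}-3u_{p+1}D$, we get $u_{p+1}=0$. So $N=(p-1)/2$ and $H_{p+1}=-u_nD$. Arguing as above with Lemma \ref{lem:field}(c), we find $\mu\in\FF_p$, and we take $\omega_p$.

It remains to treat (\ref{eqn:list}). If $N=3$, we take the measure (ii), whose support meets the conic $x=1$ in one twist orbit with $A\ne0$.

Let $N=4$ and $\mu=3$. The support of (ii) meets $x=\sqrt2$ in one twist orbit, so it has $\nu_8\ne0$ there, while (iii) has $\nu_8=0$. At $x=1$ the measure (iii) has $\nu_6=6(A^6+B^6)$, with $A+B=1$ and $AB=\frac23$. This equals $6\cdot\frac{11}{27}$. So for $p\ne11$ a combination of the two has index $8$. For $p=11$ the index $8$ does not occur. Indeed, $H_{14}$ would be a cubic without quadratic term vanishing at level $7$, but the three values of $D$ there have sum $3+2\delta=1$.

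Let $N=5$ and $\mu=3$, and normalize $u_{10}=1$. For $p=11$ we take $\omega_{11}$. We show that no other $p$ occurs. For $p\ge17$, the quadratic $H_{14}$ would have three roots. For $p=7,13$, the polynomial
\[
H_{18}=u_{18}-18u_{16}D+135u_{14}D^2-546u_{12}D^3+1287D^4
\]
vanishes at the primitive classes of level $9$, that is, at the roots of $3D^3-3D+1$.

If $p=13$, this gives $u_{14}=u_{16}=0$. Then $H_{16}=-D^3$, which cannot vanish at both primitive classes of level $8$. If $p=7$, it gives $(u_{14},u_{16},u_{18})=(4,3,0)$, so $H_{20}=u_{20}-D^2-D^3$. At the two primitive classes of level $10$ we have $D^2+D=1$ and $\lambda^{10}=-1$. So $J_{20}=u_{20}-2-D$, which cannot vanish at both.
\end{proof}

\section{Appendix: Four lemmas on digit sequences}\label{s:appendix}

We shall use the relations $F(p\beta,p\gamma)=pF(\beta,\gamma)-\epsilon(\beta,\gamma)$ and $|F|\le1/(p-1)$. The numbers $F(p^i\beta,p^i\gamma)$ are called the {\it shifts} of $F$. The largest value $\gamma^*$ of $\|t\gamma\|$ over the conjugates is $\frac12$ if $m=2$. For $m>2$,
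\begin{equation}\label{eqn:gammastar}
\frac12-\gamma^*=\frac1{2m},\quad\frac1m,\quad\frac2m
\end{equation}
according as $m$ is odd, $4\mid m$, or $m\equiv2\pmod4$. Call a class {\it spherical} if $\epsilon=0$ at all conjugates.

\begin{lem}\label{lem:small}
{\rm(a)} The spherical classes are those of order $3$ when $m=4,6,10$, those of order $4$ or $5$ when $m=6$, and $\pm2\gamma$ when $m=10$.

{\rm(b)} Let $p\ge5$, and suppose $4R<p(p-1)$ or $R\le25$. If a non-spherical class of level $R$ is admissible, then $2R$ is divisible by $p-1$ or $p+1$, or by one of $13,21,24,26$ if $p=5$, or by one of $25,48,50$ if $p=7$.

{\rm(c)} No primitive class is admissible if $(p,R)$ is one of $(5,8)$, $(5,14)$, $(5,22)$, $(7,9)$, $(7,15)$, $(11,25)$.
\end{lem}

\begin{proof}
(a) A class is spherical if and only if $\|t\beta\|>\|t\gamma\|$ at all conjugates. In that case $\{0,t\beta\}$ and $\{t\gamma,t\beta+t\gamma\}$ always interlace on the circle. So the complex hypergeometric group with these parameters is finite and irreducible \cite[Theorem 4.8]{BH}. Its projective image is non-cyclic and is generated by two elements of the same order as $\beta$. This order is therefore $3$, $4$ or $5$, and the list follows from (\ref{eqn:gammastar}).

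(b) At some conjugate $F\ne0$, and then all shifts are nonzero elements of $\frac1{2R}\ZZ$. A shift with first digit $0$ has size at most $\frac1{p(p-1)}$. Any other shift has size within $\frac1{p(p-1)}$ of $\frac1p$. If $4R<p(p-1)$, all shifts therefore have the same size, which must be $\frac1{p\pm1}$.

This leaves $p=5,7$ with $R\le25$, where we look at the first two digits. For $p=7$, some shift has $294|F|\in[35,37]\cup[41,43]\cup[47,49]$, and its denominator is one of those listed. For $p=5$, some shift has $100|F|\in[15,17]\cup[19,21]\cup[23,25]$. The candidates with unlisted denominators are
\[
\tfrac4{17},\ \tfrac3{19},\ \tfrac5{32},\ \tfrac7{34},\ \tfrac7{36},\ \tfrac9{38},\ \tfrac7{44},\ \tfrac9{44},\ \tfrac7{46},\ \tfrac9{46},\ \tfrac{11}{46}.
\]
Each of them leaves $[-\frac14,\frac14]$ modulo $1$ under repeated multiplication by $5$.

(c) In these cases a nonzero $F$ must have denominator $p-1$. Then all digits are equal, so all the points $p^i\beta$ lie in $(0,\frac12)$ or all lie in $(\frac12,1)$. No primitive $\beta$ has this property.
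\end{proof}

\begin{lem}\label{lem:field}
Suppose $\mu\notin\FF_q$ and $q\equiv\pm1\pmod R$. If the sign is minus, assume that $p\ge5$, or that $p=3$ and $2R\mid q+1$.

{\rm(a)} At every conjugate of an admissible class of level $R$, the numbers $\|\gamma\|$ and $\|q\gamma\|$ lie on the same side of $\|\beta\|$.

{\rm(b)} If $R>p$, some class of level $R$ is inadmissible.

{\rm(c)} If $q=p\ge7$, some class of level $(p-1)/2$ or $(p+1)/2$ is inadmissible.

{\rm(d)} If $2R=q+1$, no conjugate of an admissible class has $\|\gamma\|>\|\beta\|=\frac12-\frac1{q+1}$.
\end{lem}

\begin{proof}
Note that $m>2$ and $m\nmid R$, so no conjugate of $\gamma$ lies in $\frac1R\ZZ$.

(a) Put $d_i=\epsilon(p^i\beta,p^iq\gamma)-\epsilon(p^i\beta,p^i\gamma)\in\{0,\pm1\}$ and $Z_i=\sum_{l\ge0}d_{i+l}p^{-l-1}$. Since $q\beta=\pm\beta$, we have
\[
\pm Z_i\equiv(q\mp1)F(p^i\beta,p^i\gamma)\pmod1.
\]
So $2Z_i\in\ZZ$, and $Z_i\in\ZZ$ if $r\mid q\mp1$. Also $|Z_i|\le1/(p-1)$, with equality only if the $d_i$ are all $1$ or all $-1$. When $q\equiv1\pmod R$ this cannot happen, because the $d_i$ sum to zero over a period. In every case $Z_i=0$, and hence $d_i=pZ_i-Z_{i+1}=0$.

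(b) Suppose all classes of a level $R\ge3$ are admissible. Let $u=m\|q/m\|$, an integer greater than $1$ and prime to $m$. By (a), no multiple of $1/R$ lies between $1/m$ and $u/m$. So $m>R$, and then $u/m<1/R$.

Let $\ell\le u$ be the least prime not dividing $m$, and let $t$ be the least power of $\ell$ with $tu/m>1/R$. Then $t/m<1/R$ and $tu/m<\ell/R$. If $\ell<R$, this contradicts (a) at the conjugate $t/m$. So every prime less than $R$ divides $m$. Since $p\nmid m$, we get $R\le p$.

(c) Suppose the contrary, and apply the preceding argument with $R=(p+1)/2$. It gives $6\mid m$, $u\ge R$ and $m>uR>2p$. Hence $u=p$ and $m>pR$. For $p=7$, the cases $m=30,36$ contradict (a), because $7/m<1/4<\|49/m\|$. So $m>9R$ for every $p$.

Either both of $m/3\pm1$ or both of $m/3\pm3$ are prime to $m$. So there are conjugates of $\gamma$ on both sides of $\frac13$, at distance less than $\frac1{3R}$. Now $\frac13$ is an endpoint of an interval $I=(\frac jR,\frac j{R-1})$ of length at least $\frac1{3R}$, and thus some conjugate $\gamma$ lies in $I$. By (a), all $\|p^i\gamma\|$ lie in $I$. But $|p\theta-2j|<\theta$ for $\theta\in I$. So this periodic sequence is strictly decreasing, which is absurd.

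(d) Write $\gamma=\frac12+\theta$ with $0<|\theta|<\frac1{q+1}$. For some $i$ we have $\frac1{q+1}<q^i|\theta|<\frac q{q+1}$. Then $\|q^i\gamma\|<\|\beta\|$, contrary to (a).
\end{proof}

\begin{lem}\label{lem:three}
Let $p=3$. If a class of level $7$ is admissible, then no class of level $4$ or $5$ is.
\end{lem}

\begin{proof}
Suppose the contrary. If a prime level does not divide $m$, one admissible class makes all classes of that level admissible. We apply Lemma \ref{lem:field}(b) with $q=27$ and $q=9$.

If $7\nmid m$, then $m$ divides $26$ or $4$. If the class of level $4$ is admissible, or if $5\nmid m$, then $m$ divides $8$ or $10$. Each conclusion implies the hypothesis of the other statement. So either $m\in\{2,4\}$, or $35\mid m$ and a class of level $5$ is admissible.

The first case fails because $F(\frac17,\frac12)=\frac{13}{28}$ and $F(\frac17,\frac14)=\frac9{28}$. In the second, (\ref{eqn:gammastar}) gives a conjugate $(\beta,\gamma)$, with $\beta$ of order $5$, for which $\|\gamma\|>\frac12-\frac1{30}$. Then $(\beta,\gamma)$ or $(3\beta,3\gamma)$ contradicts Lemma \ref{lem:field}(d) with $q=9$.
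\end{proof}

\begin{lem}\label{lem:pair}
Let $p\ge5$, $R>p$ and $p\nmid R(R+1)$. Suppose all classes of level $R$, and all but at most one class of level $R'=R+1$, are admissible. Then $2R+1$ is a power of $p$.
\end{lem}

\begin{proof}
Both levels have an admissible primitive class, and these are not spherical. If $R\le24$, Lemma \ref{lem:small}(b) leaves $R=8,12,13,21$ for $p=5$, $R=8,15,24$ for $p=7$, and $R=24$ for $p=11$. Part (c) of that lemma removes all but $2R+1=25,49$.

So let $R\ge25$, and suppose $2R+1$ is not a power of $p$. Let $j_0=3$ if $R\ge38$, and $j_0=2$ otherwise, so that $4\sin(\pi j_0/R)<1$. Let $\pm\beta_0$ be the inadmissible class, or any class of level $R'$ if there is none. The nonzero algebraic integer $(1-e^{2\pi i\gamma})(1-e^{2\pi i\beta_0})$ has a conjugate of modulus at least $1$. Passing to that conjugate, we may assume that $\|\gamma\|$ and $\|\beta_0\|$ exceed $j_0/R$.

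For $1\le j\le j_0$, the expansions $F=F(j/R,\gamma)$ and $F'=F(j/R',\gamma)$ then begin with the digit $1$, and
\[
Z=2R'F'-2RF
\]
is an integer. For $q=p^i$, the digit of $F$ in position $i$ minus that of $F'$ is
\[
2\,\#(I\cap\ZZ)-\#\big(I\cap(\ZZ+q\gamma)\big)-\#\big(I\cap(\ZZ-q\gamma)\big),\qquad I=I_j(q)=\Big(\frac{jq}{R'},\frac{jq}R\Big].
\]
Call the points of $\ZZ\pm q\gamma$ {\it marked}. If $I_j(q)$ contains an integer or a marked point, then $I_j(pq)$ contains a point of the same kind.

The two expansions differ, since otherwise $Z=2F'\in(0,1)$. Let their first nonzero difference be $\Delta$, occurring at $q=q_j$, and put $\xi=q_j/R$. Write $pF'=1+\vartheta'$ and $pq_j(F-F')=\Delta+\vartheta$. Then
\begin{equation}\label{eqn:xi}
\xi\Big(1+\vartheta'-\frac{pZ}2\Big)=\Delta+\vartheta,\qquad|\vartheta'|\le\frac1{p-1},\quad|\vartheta|\le\frac2{p-1}.
\end{equation}
So $Z\le0$ if $\Delta>0$, and $Z\ge1$ if $\Delta<0$. It follows that
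\begin{equation}\label{eqn:bounds}
\xi\le\frac{2p}{p-2}\ \ (\Delta>0),\qquad
\xi\le\frac{2(p+1)}{p(p-3)}\ \ (\Delta=-1),\qquad
\xi\le\frac4{p-3}\ \ (\Delta=-2).
\end{equation}
If $R\ge2jp$, the second digit of $F'$ is nonnegative, and so
\begin{equation}\label{eqn:theta}
\vartheta'\ge-\frac1{p(p-1)}.
\end{equation}

{\it Case 1: $\Delta>0$ for some $j\le2$.}
Put $q=q_j$. There is an integer $l\le j\xi$ with $R\le jq/l<R'$. As $p\nmid R$, the number $jq/l$ is not an integer. So $l/j\in\{\frac32,2,\frac52,3\}$, and (\ref{eqn:xi}) forces $Z=0$.

The value $2$ would give $2R+1=q$. If $l/j\ge\frac52$, then $p\le7$, $q\ge125$ and $R>40$. Now (\ref{eqn:theta}) gives $\xi\le2p^2/(p^2-p-1)$. Hence $p=l=5$, and $jq/l$ is an integer, which is not so. Thus $j=2$ and $l=3$, and $\xi<3R'/2R\le1.56$.

In particular $\Delta<0$ for $j=1$, and $q_1\le2R<pq$. So $I_1(q)$, which has length less than $0.06$, contains both $\frac32$ and a marked point. Therefore $I_2(q)$ contains no marked point, and $\Delta=2$. Now (\ref{eqn:xi}) gives $\xi\ge2-4/p$, so $p\le7$.

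The interval $I_2(pq)$ then has length less than $1$ and contains an integer, so the next difference is nonnegative. This improves the bound to $\xi\ge2-2/p-2/p^2$. For $p=7$ it exceeds $1.56$. For $p=5$ it is $1.52$, but then $R\ge83$ and $\xi<1.519$. So Case 1 does not occur.

{\it Case 2: $\Delta<0$ for both $j=1$ and $j=2$.}
Put $q=\max(q_1,q_2)$, and let $\xi\le2$ and $\Delta$ belong to a $j$ attaining the maximum. The intervals $I_1(q)$ and $I_2(q)$ have length at most $\frac2{13}$ and contain marked points $v_1$ and $v_2$.

If $\Delta=-2$, then $I_j(q)$ contains two marked points whose midpoint is half an odd integer. So $\|q\gamma\|\ge\frac12-\frac1{13}$, which is incompatible with $|2v_1-v_2|\le\frac2{13}$. Hence $\Delta=-1$. By (\ref{eqn:bounds}), $\xi\le\frac65$, and $\xi\le\frac47$ unless $p=5$. One of $v_2\pm v_1$ is a positive integer $l$.

Suppose $v_2+v_1=l$. Then $R\le3q/l<R'$ and $l\le3$, so $l=2$. Thus $p=5$, $R=(3q-1)/2$ and $\frac23<\xi\le\frac{25}{37}$. The interval $I_j(5q)$ contains a marked point and no integer, so $\vartheta\le-\frac1{10}$. By (\ref{eqn:xi}) and (\ref{eqn:theta}), we get $\xi\ge\frac{22}{31}$ if $Z=1$, and $\xi\le\frac25$ if $Z\ge2$. Both are impossible.

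Suppose $v_2-v_1=l$. Then $l=1$ and $2q/R'-q/R<1<2q/R-q/R'$. This gives $q-2\le R\le q$, and so $R=q-2$. Hence $p=5$, $R\ge123$ and $j_0=3$. Now
\[
I_j(q)=j+\Big(\frac j{q-1},\frac{2j}{q-2}\Big].
\]
The case $j=1$ shows that $\|q\gamma\|\le2/(q-2)$. So $I_3(q)$ contains neither an integer nor a marked point. Then $q_3\ge5q$, which contradicts (\ref{eqn:bounds}).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar} A. Baragar, \emph{The Markoff equation and equations of Hurwitz}, Ph.D. Thesis, Brown University, 1991.

\bibitem{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. {\bf 95} (1989), 325--354.

\bibitem{BGS} J. Bourgain, A. Gamburd and P. Sarnak, \emph{Strong approximation and Diophantine properties of Markoff triples}, J. Amer. Math. Soc. {\bf 39} (2026), 177--204.

\bibitem{Bow} B. H. Bowditch, \emph{A proof of McShane's identity via Markoff triples}, Bull. London Math. Soc. {\bf 28} (1996), 73--78.

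\bibitem{Chen1} W. Y. Chen, \emph{Nonabelian level structures, Nielsen equivalence, and Markoff triples}, Ann. of Math. (2) {\bf 199} (2024), 301--443.

\bibitem{Chen2} W. Y. Chen, \emph{Stable reduction and large Nielsen orbits on generalized Markoff surfaces}, arXiv:2610.16407.

\bibitem{DM} B. Dubrovin and M. Mazzocco, \emph{Monodromy of certain Painlev\'e-VI transcendents and reflection groups}, Invent. Math. {\bf 141} (2000), 55--147.

\bibitem{HTZ} H. Hu, S. P. Tan and Y. Zhang, \emph{A new identity for $\SL(2,\CC)$-characters of the once punctured torus group}, Math. Res. Lett. {\bf 22} (2015), 485--499.

\bibitem{IN} Y. Ihara and H. Nakamura, \emph{On deformation of maximally degenerate stable marked curves and Oda's problem}, J. Reine Angew. Math. {\bf 487} (1997), 125--151.

\bibitem{Jiang} M. Jiang, \emph{An explicit uniform connectivity bound for generalized Markoff graphs}, arXiv:2611.24452.

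\bibitem{KN} N. Kingsbury-Neuschotz, \emph{Strong approximation for the relative character variety of the four-times punctured sphere}, arXiv:2603.04096.

\bibitem{Mar1} D. E. Martin, \emph{A new proof of Chen's theorem for Markoff graphs}, Invent. Math. {\bf 241} (2025).

\bibitem{Mar2} D. E. Martin, \emph{Markoff triples and Nielsen equivalence in $\SL_2(\FF_p)$}, arXiv:2510.07577.

\bibitem{MW} D. McCullough and M. Wanderley, \emph{Nielsen equivalence of generating pairs of $\SL(2,q)$}, Glasg. Math. J. {\bf 55} (2013), 481--509.

\bibitem{Nak} H. Nakamura, \emph{Tangential base points and Eisenstein power series}, in: Aspects of Galois Theory, London Math. Soc. Lecture Note Ser. {\bf 256}, Cambridge Univ. Press, 1999, 202--217.

\bibitem{TWZ} S. P. Tan, Y. L. Wong and Y. Zhang, \emph{Generalized Markoff maps and McShane's identity}, Adv. Math. {\bf 217} (2008), 761--813.

\bibitem{Weil} A. Weil, \emph{Jacobi sums as ``Gr\"ossencharaktere''}, Trans. Amer. Math. Soc. {\bf 73} (1952), 487--495.

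\end{thebibliography}
\end{document}
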